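# The edge of the planar Coulomb gas at every temperature: Gumbel law, Poisson outliers and exact tail asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the farthest particle of the β-Ginibre ensemble has Gumbel fluctuations for every $\beta>0$, and we identify the centering up to its constant term. For general potentials with a smooth connected droplet, the outliers converge to an explicit Poisson process. Both results follow from exact asymptotics for all correlation functions outside the droplet, valid as soon as the distance to the droplet is large compared with the interparticle spacing. We also prove a ratio limit theorem for the partition function, and Wen's edge exponent for the occupation numbers of the Laughlin state. No assumption is made on the phase of the gas.

## 1. Introduction

### 1.1 Setting

Identify $\mathbb R^2$ with $\mathbb C$. Fix $\beta>0$ and put $g(x)=-\log|x|$ and $R=\sqrt N$. The Coulomb gas is the probability measure with density proportional to
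$$\prod_{i<j}|x_i-x_j|^\beta\ \prod_{i=1}^N e^{-\beta V_N(x_i)},\qquad V_N(x)=NV(x/R).$$
The interparticle spacing is of order one. We write $\rho_k$ for the correlation functions. The *β-Ginibre ensemble* is the case $V=|x|^2/2$.

Let $V$ be continuous, with $\liminf_{x\to\infty}V(x)/\log|x|>1$. Let $\mu_V$ be the equilibrium measure and $S$ its support. Let $\zeta_V=g*\mu_V+V-c_V$ be the effective potential, which vanishes on $S$. We assume throughout:

**(H)** $S$ is the closure of a connected open set with $C^\infty$ boundary. Near $S$, the potential $V$ is $C^\infty$ and $m:=\Delta V/2\pi>0$. Outside $S$, $\zeta_V>0$.

Then $\mu_V=m\mathbf 1_S$. Set
$$\Sigma=RS,\quad \mu_N=m(\cdot/R)\mathbf 1_\Sigma,\quad \zeta=\zeta_N=N\zeta_V(\cdot/R),\quad d(x)=\operatorname{dist}(x,\Sigma),\quad \alpha=1-\beta/4 .$$
Let $\hat x$ denote a point of $\Sigma$ nearest to $x$.

We identify a configuration with the measure $X=\sum_i\delta_{x_i}$. Given a density $\mu$ of integer mass $n$, a function $W$, and a configuration of $n$ points, put
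$$\nu=X-\mu,\qquad F(X,\mu)=\tfrac12\iint_{x\ne y}g(x-y)\,d\nu\,d\nu,\qquad \mathcal H=F(X,\mu)+X(W),$$
$$Z(\mu,W)=\frac1{n!}\int e^{-\beta\mathcal H},\qquad \Psi(\mu,W)=\log Z(\mu,W)+\alpha\int\mu\log\mu .$$
The *gas $(\mu,W)$* has density proportional to $e^{-\beta\mathcal H}$. Expanding $F$ shows that the Coulomb gas is the gas $(\mu_N,\zeta_N)$. Write $\Psi_N=\Psi(\mu_N,\zeta_N)$.

We use one result on Coulomb gases from the literature, the thermodynamic limit of Leblé and Serfaty [LS1, Corollary 1.1]. In our notation it states that
$$\Psi_N=-f_\beta N+o(N),\tag{1.1}$$
where $f_\beta$ does not depend on $V$. It is the dimensionless free energy per particle at unit density. The Ginibre partition function gives $e^{f_2}=1/(\pi\sqrt2)$.

### 1.2 Previous results

At $\beta=2$ the gas is determinantal. Rider [R] proved the Gumbel law for the Ginibre ensemble, and Chafaï and Péché [CP] extended it to radial potentials. Ma and Meng [MM] recently obtained sharp rates. Ameur and Cronvall [AC] found the exterior asymptotics of the kernel.

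For other fixed $\beta$, the best results on the farthest particle that I know of are upper bounds. Ameur [A] confined the gas to distance $O(\sqrt{\log N})$ from $\Sigma$. Thoma [T] proved $\rho_1\le Ce^{-\beta\zeta}$. For β-Ginibre he deduced that, in probability,
$$\max_i|x_i|\le\sqrt N+\sqrt{(\log N-\log\log N+O(1))/2\beta}.$$
He asked for lower bounds, and noted that his inequality misses the correct $\log\log N$ term.

The Gumbel law for all $\beta$ is a conjecture supported by the simulations of Chafaï and Ferré [CF]. Can, Forrester, Téllez and Wiegmann [CFTW] predicted the decay of the edge density from a Gaussian fluctuation formula.

The known fluctuation theorems do not reach the outliers, which lie at distance of order $\sqrt{\log N}$ from $\partial\Sigma$. The results of [LS2, BBNY, AS] concern either macroscopic test functions or the bulk. The Poisson limits in [La] concern $\beta$ of order $1/N$. Boursier and Leblé [BL] recently established a fluid phase at small $\beta$; we do not use their work.

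### 1.3 New results

**Theorem A (Gumbel law).** *For the β-Ginibre ensemble with any $\beta>0$, put*
$$\gamma_N=\log N-\Big(1+\frac\beta2\Big)\log\log N+2f_\beta+\log\pi+\Big(\frac\beta2-1\Big)\log\frac{\pi\beta}2 .$$
*Then for every $y\in\mathbb R$,*
$$\mathbb P\Big(\max_i|x_i|\le\sqrt N+\sqrt{\frac{\gamma_N}{2\beta}}+\frac y{\sqrt{2\beta\gamma_N}}\Big)\longrightarrow e^{-e^{-y}} .$$

At $\beta=2$ this gives Rider's centering $\gamma_N=\log N-2\log\log N-\log2\pi$.

**Theorem B (universality of the outliers).** *Assume (H), and put*
$$a_N=\frac12\log N-\frac{\beta+2}4\log\log N,\qquad C_\beta=\frac{e^{f_\beta}}2\Big(\frac{\pi\beta}2\Big)^{(\beta-2)/4}.$$
*The points $(\hat x_i/R,\ \beta\zeta(x_i)-a_N)$ with $x_i\notin\Sigma$ converge in law, on $\partial S\times(-\infty,+\infty]$, to the Poisson process of intensity*
$$C_\beta\sqrt{m(p)}\,|dp|\ e^{-y}\,dy .$$

For $w\notin\Sigma$, consider the component of $\hat{\mathbb C}\setminus\Sigma$ that contains $w$. Let $G(\cdot,w)$ be its Green function, extended by zero, and let $\omega_w$ be its harmonic measure seen from $w$. Define the conformal radius $\operatorname{cr}(w)$ and a function $\tilde m$ by
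$$G(x,w)=-\log|x-w|+\log\operatorname{cr}(w)+o(1)\quad(x\to w),\qquad \log\tilde m(w)=\int\log\mu_N\,d\omega_w .$$
Throughout, $\kappa=1/50$.

**Theorem C (exterior correlations).** *Assume (H), and fix $k$ and $L_0$. Suppose that $|w_j|\le L_0R$ and that $N$ and $t=\min_j d(w_j)$ are large. Then, uniformly,*
$$\rho_k(w_1,\dots,w_k)=e^{\Psi_{N-k}-\Psi_N+O(t^{-\kappa})}\prod_{j=1}^k\frac{\tilde m(w_j)^{\alpha}\,e^{-\beta\zeta(w_j)}}{\operatorname{cr}(w_j)^{\beta/2}}\ \prod_{i<j}e^{-\beta G(w_i,w_j)} .$$

**Theorem D (ratio limit).** *Assume (H). Then $\Psi_{N+1}-\Psi_N\to-f_\beta$.*

In particular, whenever $1\ll d(w)\ll\sqrt N$,
$$\rho_1(w)\sim e^{f_\beta}\,\mu_N(\hat w)^{1-\beta/4}\,(2d(w))^{-\beta/2}\,e^{-\beta\zeta(w)} .\tag{1.2}$$

Finally, consider the Laughlin state $\prod_{i<j}(x_i-x_j)^q\prod_ie^{-q|x_i|^2/2}$, where $q\in\mathbb N$. Let $n_j$ be the mean occupation number of the orbital of angular momentum $j$, for $0\le j\le j_*:=q(N-1)$. Wen's chiral Luttinger liquid theory [We] predicts that $n_{j_*-i}$ is proportional to $i^{q-1}$; see also [MiM]. We prove this in integrated form.

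**Corollary E.** *If $1\ll L\ll\sqrt N$, then*
$$\sum_{0\le i\le L}n_{j_*-i}\sim\frac{e^{f_{2q}}\pi^{q/2}}{q!}\sqrt{\frac{2\pi N}q}\ \Big(\frac L{\sqrt N}\Big)^q .$$

### 1.4 Method

There are three ingredients.

1. **A local law at all scales, up to the edge (§2).** We combine Thoma's maximum principle for $\rho_1$ with a maximum principle for each configuration and a one-particle exchange identity. The identity is a form of Ameur's identity for Lagrange polynomials [A]. Cohen and Hernández [CH] also control the potential by resampling one particle.
2. **Vanishing of the mean shear stress at every temperature (§3).** This closes the Ward identity used in [LS2, BBNY]. We prove it by a random rearrangement inside an ellipse, with no screening construction.
3. **The ratio limit (§4).** We compare the insertion or deletion of one particle with that of $\varepsilon N$ particles. The argument is in the spirit of Widom's insertion formula [Wi] and Ginibre's inequality [G].

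### 1.5 Conventions

The constants $C,c>0$ depend on $V$, $\beta$ and the constants in the stated hypotheses. They do not depend on $N$, which is always large.

We write $[f]_B$ for the mean of $f$ over $B$, and $\bar f(x)=[f]_{B(x,1)}$. We write $\langle\lambda,\lambda'\rangle=\iint_{x\neq y}g(x-y)\,d\lambda\,d\lambda'$. The potential of a gas is $u=g*\nu$.

Fix a smooth radial cutoff $0\le\theta\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Fix a smooth radial probability density $\chi$ supported in $B(0,1)$. Put $\theta_a=\theta(\cdot/a)$ and $\chi_a=a^{-2}\chi(\cdot/a)$.

We record three consequences of (H). In an outer collar of $S$, the function $\zeta_V$ solves $\Delta\zeta_V=2\pi m$, with $\zeta_V=|\nabla\zeta_V|=0$ on $\partial S$. It is therefore smooth up to $\partial S$. Let $\mathbf n$ be the outward normal of $\Sigma$. For $0<d=d(x)\le cR$,
$$\zeta(x)=\pi\mu_N(\hat x)d^2+O(d^3/R),\qquad\nabla\zeta(x)=2\pi\mu_N(\hat x)\,d\,\mathbf n(\hat x)+O(d^2/R).\tag{1.3}$$
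Together with the growth of $V$, this gives $\zeta\ge cN\log(1+d^2/N)$ everywhere. Hence, for large $N$,
$$e^{-\beta\zeta/4}\le C(1+d)^{-30}.\tag{1.4}$$
Finally, for every disc $B$ of radius $\ell\geq1$ and every $r>0$,
$$|\{x\in B:\operatorname{dist}(x,\partial\Sigma)\le r\}|\le C\ell r,\qquad\int_{B\setminus\Sigma}(1+d)^{-3}\le C\ell,\qquad\int_{\Sigma^c}(1+d)^{-3}\le CR.\tag{1.5}$$

## 2. A local law up to the edge

Call $(\mu,W)$ *admissible*, with constant $\Lambda$, if:

- $\mu$ is a density on $\Sigma$ with integer mass $n$, and $\Lambda^{-1}\le\mu\le\Lambda$ on $\Sigma$;
- $W$ is continuous, and $\zeta/2-\Lambda\le W\le2\zeta+\Lambda$.

For a disc $B$, put $\operatorname{osc}_B=[\,|u-[u]_B|\,]_B$.

**Proposition 2.1.** *For an admissible gas, $\rho_1\le Ce^{-\beta W}$. Moreover, for all $x$ and all $a\ge1$,*
$$\rho_1\le C(1+d)^{-30},\qquad\rho_2\le C\ \text{ on }\Sigma^2,\qquad\|\operatorname{osc}_{B(x,a)}\|_{L^4(\mathbb P)}\le C\log(2+a+d(x)).\tag{2.1}$$

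**Proof.** Let $u_i=u-g(\cdot-x_i)$. The energy $F$ equals $u_i(x_i)$ plus a function of the other particles, and $\Delta u_i\le2\pi\mu$. Put $Q=e^{\beta W}\rho_1$ and $M=\sup Q$.

*Step 1: Thoma's maximum principle.* The inequality $|x-y|\le(1+|x|)(1+|y|)$ gives $e^{-\beta F}\le C_\mu\prod_i(1+|x_i|)^{-\beta}$. By dominated convergence, $Q$ is continuous and vanishes at infinity.

The function $Q$ is a positive mixture of the functions $e^{-\beta u_1}$. It is therefore subharmonic outside $\Sigma$, and Jensen's inequality gives $Q\le C\bar Q$ everywhere. Hence
$$M=\max_\Sigma Q\le C\sup_{x\in\Sigma}\mathbb EX(B(x,1)).\tag{2.2}$$

Integrating out the other particles also gives the exchange identity: for every $z$ and every $\varphi\ge0$,
$$\mathbb E\sum_i\varphi(x_i)\,e^{\beta(u_i(x_i)-u_i(z))}=Q(z)\int\varphi\,e^{-\beta W}\le CM\int\varphi .\tag{2.3}$$

*Step 2: differences of the potential.* We claim that for all $x$ and $z$,
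$$\mathbb E\,e^{\frac\beta4(\bar u(x)-u(z))}\le CM\,(2+d(x)+|x-z|)^C.\tag{2.4}$$

Choose a density $0\le\sigma\le\mu$ of mass $b=1+12/\beta$, supported in $B(\hat x,C)$. Then
$$g*\sigma(y)=-b\log(2+|y-\hat x|)+O(1).$$
Consider the unit-disc average of $u+g*\sigma=g*(X-(\mu-\sigma))$. It is continuous, it is subharmonic outside the closed unit discs around the particles, and it tends to $-\infty$ at infinity. So it attains its maximum at a point $y$ with $|y-x_i|\le1$ for some $i$.

Compare its values at $x$ and $y$. Since $\bar u\le\bar u_i+C$ and $u(z)=u_i(z)-\log|z-x_i|$, we get
$$\bar u(x)-u(z)\le\bar u_i(y)-u_i(z)-(b-1)\log(2+|x_i-\hat x|)+C\log(2+d(x)+|x-z|).\tag{2.5}$$

Let $D=B(x_i,2)\setminus B(y,1)$. Since $\Delta u_i\le C$,
$$u_i(x_i)\ge[u_i]_{B(x_i,2)}-C=\tfrac14\bar u_i(y)+\tfrac34[u_i]_D-C .$$
Equivalently,
$$\tfrac14\big(\bar u_i(y)-u_i(z)\big)\le\tfrac14\big(u_i(x_i)-u_i(z)\big)+\tfrac34\big[u_i(x_i)-u_i\big]_D+C.$$
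By convexity,
$$e^{\frac\beta4(\bar u_i(y)-u_i(z))}\le Ce^{\beta(u_i(x_i)-u_i(z))}+C\int_{B(x_i,2)}e^{\beta(u_i(x_i)-u_i(z'))}\,dz' .$$

Insert this in the exponential of (2.5), and bound the term with index $i$ by the sum over all indices. The weight that appears is $\varphi(x_i)=(2+|x_i-\hat x|)^{-3}$, which is integrable. Apply (2.3) with $\varphi$ to the first term, and with $\varphi\mathbf 1_{B(z',2)}$, for each $z'$, to the second. This proves (2.4).

*Step 3: conclusion.* By Newton's theorem,
$$(\log2)\,X(B(x,1))\le\bar u(x)-[u]_{\partial B(x,2)}+C.$$
So (2.4) and Jensen's inequality give
$$\mathbb E\,e^{cX(B(x,1))}\le CM\qquad(x\in\Sigma).\tag{2.6}$$
With (2.2), this yields $M\le C\log(CM)$. Since $M$ is finite, $M\le C$. The bounds on $\rho_1$ follow, using (1.4).

The mean value inequality of Step 1 holds for $e^{\beta W(x)+\beta W(y)}\rho_2(x,y)$ in each variable. Thus, on $\Sigma^2$, (2.6) gives
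$$\rho_2(x,y)\le C\,\mathbb E\big[X(B(x,1))X(B(y,1))\big]\le C.$$

Finally, (2.4) gives $\|(\bar u(x)-u(z))_+\|_{L^4}\le C\log(2+d(x)+|x-z|)$. Averaging over $z\in B(y,1)$, and then exchanging $x$ and $y$, gives the corresponding bound for $|\bar u(x)-\bar u(y)|$. We also have
$$[\,|u-\bar u(y)|\,]_{B(y,1)}=2\,[(\bar u(y)-u)_+]_{B(y,1)}.$$
Covering $B(x,a)$ by $O(a^2)$ unit discs proves the last bound in (2.1). ∎

Call a gas $(\mu,W)$ *controlled* if $0\le\mu\le C\mathbf 1_\Sigma$ and (2.1) holds.

**Remark 2.2.** Let $\eta$ be a bounded signed density on $\Sigma$, with mass zero and $\|\eta\|_{L^1}\le C$. The pairs $(\mu,W)$ and $(\mu-\eta,W-g*\eta)$ define the same law. The mean oscillation of $g*\eta$ on every disc is at most $C$, because $g\in\mathrm{BMO}$. So if the second pair is admissible and $0\le\mu\le C\mathbf 1_\Sigma$, the first pair is controlled.

For a kernel $K(x,y)$, put
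$$\Gamma(K)=\mathbb E\iint_{x\ne y}K\,d\nu\,d\nu .$$
The signed measure $\Gamma$ has density
$$\Gamma(x,y)=\rho_2(x,y)-\rho_1(x)\mu(y)-\mu(x)\rho_1(y)+\mu(x)\mu(y).$$
We say that $K$ has *size $A$ at scales $(a,a')$* if $|D_x^iD_y^jK|\le CAa^{-i}a'^{-j}$ for $i,j\le2$. When $a=a'$ we say *at scale $a$*.

**Lemma 2.3.** *For a controlled gas and $a,a'\ge1$, the following hold.*

1. *If $\varphi$ is supported in a disc of radius $a$, then $\|\nu(\varphi)\|_{L^2}\le Ca^2\|D^2\varphi\|_\infty\log2a$.*
2. *Suppose that $K$ has size $A$ at scales $(a,a')$, and that its support is covered by $\mathcal N$ products of discs of radii $a$ and $a'$. Then*
$$\Big|\Gamma(K)+\int K(x,x)\rho_1(x)\,dx\Big|\le C\mathcal NA\log(2a)\log(2a').$$
3. *The density of $\Gamma$ is bounded on $\Sigma^2$, and $|\Gamma|(B(x,1)\times B(y,1))\le C(1+d(x))^{-6}$ for all $x,y$.*

**Proof.** For $\varphi$ supported in $B=B(x,a)$ we have $2\pi\nu(\varphi)=-\int(u-[u]_B)\Delta\varphi$. Therefore
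$$|\nu(\varphi)|\le CY_B\,a^2\|D^2\varphi\|_\infty,\tag{2.7}$$
where $Y_B=\operatorname{osc}_B$ if $d(x)\le2a$, and $Y_B=\operatorname{osc}_B\mathbf 1_{X(B)\ge1}$ otherwise. By (2.1) and Hölder's inequality,
$$\|Y_B\|_{L^2}\le C\log(2a)\,(1+d(x)/a)^{-6}.$$
This proves part 1. It also gives $\|(X+\mu)(B(x,1))\|_{L^2}\le C(1+d(x))^{-6}$, which with (2.1) proves part 3. For part 2, take a partition of unity, apply (2.7) in each variable, and use the Cauchy–Schwarz inequality. ∎

## 3. The Ward identity closes at every temperature

For a compactly supported smooth vector field $\psi$, with $W$ Lipschitz near its support, define
$$\mathcal R(\psi)=\beta\,\mathbb E\Big[\int\psi\cdot\nabla u\,d\mu+X(\psi\cdot\nabla W)\Big]-\alpha\int\operatorname{div}\psi\,d\mu .$$

**Proposition 3.1.** *Let $(\mu,W)$ be controlled, and let $B$ be any disc of radius $\ell\ge C$. Suppose that $|\nabla\mu|+|\nabla W|\le C/\ell$ in the interior of $\Sigma\cap2B$. If $\psi$ is supported in $B$ and $|D^j\psi|\le\ell^{1-j}$ for $j\le3$, then*
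$$|\mathcal R(\psi)|\le C\ell^{2-\kappa}.$$

The disc $B$ may cross $\partial\Sigma$. In this section we set
$$a=\ell^{1/50},\qquad s=a^{-3},\qquad\delta=a^{10},\qquad r=a^{15},$$
and we define the mean shear stress by
$$T(x)=\int\theta_a(z)\,\frac{\bar z}z\,\Gamma(x,x+z)\,dz .$$
Here $\bar z$ is the complex conjugate. The *dyadic piece at scale $b$* of a kernel, in a variable $z$, is its product with $(\theta_{2b}-\theta_b)(z)$.

**Lemma 3.2.** *If $B(x_0,10r)\subset\Sigma\cap2B$, then $|[T]_{B(x_0,r)}|\le C/a$.*

**Proof.** Take $x_0=0$.

*Step 1: the rearrangement.* For $\vartheta\in\mathbb R$, define the area-preserving linear maps
$$Lz=z\cosh s+e^{i\vartheta}\bar z\sinh s,\qquad Az=L^{-1}(iLz)=iL^2z .$$
The map $A$ preserves $|Lz|$. The function $\phi=g\circ A-g$ is homogeneous of degree zero, and
$$\phi(z)=-2s\operatorname{Re}(e^{i\vartheta}\bar z/z)+O(s^2),\qquad|D^j\phi(z)|\le Cs|z|^{-j}.\tag{3.1}$$

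Let $0\le\xi\le1$ be a smooth function of $|Lx|$, equal to $1$ for $|Lx|\le r$ and to $0$ for $|Lx|\ge r+\delta$, with $|D^j\xi|\le C\delta^{-j}$. Let $P$ be the Markov kernel that moves $x$ to $Ax$ with probability $\xi(x)$, and otherwise leaves it fixed. Since $\xi\circ A=\xi$, the kernel $P$ preserves Lebesgue measure.

Apply $P$ independently to all the particles. By Jensen's inequality,
$$\int e^{-\beta P^{\otimes n}\mathcal H}\le\int P^{\otimes n}e^{-\beta\mathcal H}=\int e^{-\beta\mathcal H}.$$
A second use of Jensen's inequality gives $\mathbb E[P^{\otimes n}\mathcal H-\mathcal H]\ge0$.

Put $K=(P\otimes P)g-g$, where $g$ stands for the kernel $g(x-y)$. Put $\tau=\mu P-\mu=\xi\,(\mu\circ A^{-1}-\mu)$. Expanding the energy gives
$$P^{\otimes n}\mathcal H-\mathcal H=\tfrac12\iint_{x\ne y}K\,d\nu\,d\nu+\int u\,d\tau+X\big((P-1)(g*\tau+W)\big)-\tfrac12\langle\tau,\tau\rangle .$$
The density $\tau$ has mass zero, is supported in $B(0,2r)$, and is $O(r/\ell)$. By (2.1), the last three terms have expectations $O(r^3\log r/\ell)$, $O(r^5/\ell)$ and $O(r^6/\ell^2)$. Hence
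$$\Gamma(K)\ge-Cr^5/\ell .\tag{3.2}$$

We have $K(x,y)=K_0(x,y)+K_1(x,y)+K_1(y,x)$, where
$$K_0=\xi(x)\xi(y)\,\phi(x-y),\qquad K_1=\xi(x)(1-\xi(y))\,\big(g(Ax-y)-g(x-y)\big).$$
We estimate both kernels with Lemma 2.3.

*Step 2: the interface term.* Decompose $K_1\cdot(1-\theta_{4r}(y))$ dyadically in $y$. The piece at scale $b\ge4r$ has size $r/b$ at scales $(\delta,b)$, with $\mathcal N\le C(r/\delta)^2$, and it vanishes on the diagonal. These pieces contribute $O((r/\delta)^2\log^2r)$ in total.

In $K_1\theta_{4r}(y)$, treat the two terms containing $g(A'x-y)$, $A'\in\{A,\mathrm{Id}\}$, separately. Decompose each in the variable $z=A'x-y$. When $|z|\le C\delta$, the factor $\xi(x)(1-\xi(y))$ confines both points to an elliptic annulus of area $O(r\delta)$. There are four contributions:

- The part cut off by $\theta_1(z)$ contributes $O(r\delta)$, because $\Gamma$ has a bounded density and $g$ is locally integrable.
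- The dyadic piece at scale $1\le b\le\delta$ has size $\log2b$ at scale $b$, with $\mathcal N\le Cr\delta/b^2$. The sum of these bounds is $O(r\delta)$.
- The remainder has size $\log r$ at scale $\delta$, with $\mathcal N\le C(r/\delta)^4$. It contributes $O((r/\delta)^4\log^3r)$.
- The diagonal terms in Lemma 2.3(2) add up to at most $C\log r\int\xi(1-\xi)\le Cr\delta\log r$.

Since $\delta=r^{2/3}$, we conclude that $|\Gamma(K_1)|\le Cr^{5/3}\log r$.

*Step 3: the interior term.* Decompose $K_0$ in the variable $z=x-y$. The dyadic piece at scale $a\le b\le\delta$ has size $s$ at scale $b$, with $\mathcal N\le Cr^2/b^2$. These pieces contribute $O(sr^2a^{-2}\log^2a)$. The part beyond scale $\delta$ contributes $O((r/\delta)^4\log^2r)$.

In the remaining part $K_0\,\theta_a(x-y)$, replace $\xi(x)\xi(y)$ by $\mathbf 1_{B(0,r)}(x)$. This affects only a set of $x$ of area $O(sr^2)$. Then replace $\phi$ by its leading term in (3.1). Each replacement costs $O(s^2r^2a^2)$. Altogether,
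$$\Gamma(K)=-2s\operatorname{Re}\Big(e^{i\vartheta}\int_{B(0,r)}T\Big)+O\big(s^2r^2a^2+sr^2a^{-2}\log^2a+r^{5/3}\log r\big).$$
Combine this with (3.2), divide by $sr^2$, and optimize over $\vartheta$:
$$|[T]_{B(0,r)}|\le C\Big(sa^2+\frac{\log^2a}{a^2}+\frac{\log r}{sr^{1/3}}+\frac{r^3}{s\ell}\Big)\le\frac Ca .\qquad∎$$

**Proof of Proposition 3.1.** The function $e^{-\beta\mathcal H}$ is $W^{1,1}$ in each variable near the support of $\psi$. Integration by parts gives
$$\beta\,\mathbb E\sum_i\psi(x_i)\cdot\nabla_i\mathcal H=\mathbb EX(\operatorname{div}\psi).$$
Regard $\psi$ as complex-valued, and put $K_\psi(x,y)=\operatorname{Re}\frac{\psi(x)-\psi(y)}{x-y}$. Substituting $X=\nu+\mu$ and symmetrizing, we obtain
$$\beta\,\mathbb E\Big[\int\psi\cdot\nabla u\,d\mu+X(\psi\cdot\nabla W)\Big]=\mathbb EX(\operatorname{div}\psi)+\frac\beta2\,\Gamma(K_\psi).$$
By Lemma 2.3(1), $\mathbb E\nu(\operatorname{div}\psi)=O(\log\ell)$. So it suffices to prove that
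$$\Gamma(K_\psi)=-\tfrac12\mathbb EX(\operatorname{div}\psi)+O(\ell^2/a).\tag{3.3}$$

Decompose $K_\psi\,(1-\theta_a(x-y))$ dyadically in $x-y$. For $a\le b\le10\ell$, the piece at scale $b$ has size $1$ at scale $b$, with $\mathcal N\le C\ell^2/b^2$. For $b>10\ell$, only one variable can lie in $B$. The piece then consists of a kernel of size $\ell/b$ at scales $(\ell,b)$, with $\mathcal N\le C$, and its transpose. The total contribution is $O(\ell^2a^{-2}\log^2a)$.

For $z=y-x$ with $|z|\le2a$, Taylor's formula gives
$$K_\psi(x,y)=\tfrac12\operatorname{div}\psi(x)+\operatorname{Re}\big(\bar\partial\psi(x)\,\bar z/z\big)+O(a/\ell)\mathbf 1_{2B}(x).$$
Multiply by $\theta_a(z)$ and apply $\Gamma$. By Lemma 2.3(3), the error term contributes $O(\ell a^3)$. By Lemma 2.3(2), the first term contributes
$$-\tfrac12\mathbb EX(\operatorname{div}\psi)+O(\ell^2a^{-2}\log^2a).$$

The second term contributes $\operatorname{Re}\int T\,\bar\partial\psi$. By Lemma 2.3(3), $\int_{B(x,1)}|T|\le Ca^2(1+d(x))^{-6}$. Replacing $\bar\partial\psi$ by its means over discs of radius $r$ therefore gives
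$$\int T\,\bar\partial\psi=\int\bar\partial\psi(x)\,[T]_{B(x,r)}\,dx+O(\ell ra^2).$$
The points $x$ with $B(x,10r)\subset\Sigma$ contribute $O(\ell^2/a)$, by Lemma 3.2. The others contribute $O(\ell ra^2)$, by (1.5). This proves (3.3). ∎

## 4. Proof of Theorem D

### 4.1 Changing the background

A dilation by $\lambda$ multiplies $Z$ by $\lambda^{2\alpha n}$ and adds $-2n\log\lambda$ to $\int\mu\log\mu$. So $\Psi$ is invariant under dilations, and $\Psi_n=\Psi(\frac nN\mu_N,\frac nN\zeta)$.

For $n/N$ and $v$ in $[\frac12,2]$, Proposition 2.1, (1.4) and (1.5) give
$$\big|\partial_v\log Z(\tfrac nN\mu_N,v\zeta)\big|=\beta\,\mathbb EX(\zeta)\le CR.$$
Therefore
$$\Psi(\tfrac nN\mu_N,\zeta)=\Psi_n+O(|n-N|/R).\tag{4.1}$$

Fix a sign $\sigma\in\{+1,-1\}$ and a large number $b$. In this section $N$ is large depending on $b$, and constants depend on $b$ only where indicated. Choose a disc $B(x_0,10c_0R)\subset\Sigma$ with $c_0>0$ fixed. Define a set of sites and, for each subset $I$ of it, a background:
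$$\mathcal Z=b^2\mathbb Z^2\cap B(x_0,c_0R),\qquad\mu_I=\mu_N+\sigma\sum_{z\in I}\chi_b(\cdot-z).$$

**Lemma 4.1.** $\Psi(\mu_I,\zeta)=\Psi_{N+\sigma|I|}+O(|I|b^{-\kappa})$.

**Proof.** Suppose that a path of backgrounds satisfies $\dot\mu=-\operatorname{div}(\mu\psi)$ in $\Sigma$, with $\psi\cdot\mathbf n=0$ on $\partial\Sigma$. Then
$$\dot F=-\int\psi\cdot\nabla u\,d\mu,\qquad\Big(\int\mu\log\mu\Big)^{\cdot}=-\int\operatorname{div}\psi\,d\mu.$$
Consequently
$$\dot\Psi=\mathcal R(\psi)-\beta\,\mathbb EX(\psi\cdot\nabla\zeta).\tag{4.2}$$

First follow the path $\mu^r=\mu_N+\sigma\sum_{z\in I}\chi_r(\cdot-z)$, for $b\le r\le c_0R$. The $j$-th derivative of the sum is $O(b^{-2}r^{-j})$. So the pairs $(\mu^r,\zeta)$ are admissible, uniformly in large $b$. We may take $\psi=\sum_{z\in I}\psi_z$, where
$$\psi_z(x)=\sigma\,\frac{x-z}r\,\frac{\chi_r(x-z)}{\mu^r(x)},\qquad|D^j\psi_z|\le Cr^{-3}r^{1-j}.$$
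Each $\psi_z$ is supported in $B(z,r)\subset\Sigma$. Proposition 3.1 gives $|\dot\Psi|\le C|I|r^{-1-\kappa}$, whose integral is $O(|I|b^{-\kappa})$.

Next interpolate linearly from $\mu^{c_0R}$ to $(1+\sigma|I|/N)\mu_N$. Solve the Neumann problem in the smooth connected domain $\Sigma$, and extend the resulting field smoothly to a small macroscopic neighbourhood. This gives a field $\psi$ with $|D^j\psi|\le C|I|R^{-2}R^{1-j}$. Proposition 3.1 gives $|\mathcal R(\psi)|\le C|I|R^{-\kappa}$.

Since $\psi$ is tangent to $\partial\Sigma$, (1.3) gives $|\psi\cdot\nabla\zeta|\le C|I|d^2/R^2$. The last term of (4.2) is therefore $O(|I|/R)$. We conclude by (4.1). ∎

### 4.2 Inserting and deleting particles

Let $B_z=B(z,b)$. We define two measures on $B_z$, depending on configurations $X$ and $Y$ respectively.

- If $\sigma=+1$, let $\pi_z(X,\cdot)$ be Lebesgue measure divided by $X(B_z)+1$. Let $\pi'_z(Y,\cdot)$ be the uniform probability on the particles of $Y$ in $B_z$, or zero if there are none.
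- If $\sigma=-1$, let $\pi_z(X,\cdot)=X|_{B_z}/|B_z|$. Let $\pi'_z(Y,\cdot)$ be the uniform probability on $B_z$.

Write $\mathbb E$ for the Coulomb gas and $\mathbb E_I$ for the gas $(\mu_I,\zeta)$. Put $Y=X+\sigma\sum_{z\in I}\delta_{w_z}$. Since $\zeta=0$ on each $B_z$, relabelling the particles gives, for every $\Phi\ge0$,
$$\mathbb E\int\Phi(Y,w)\,e^{-\beta(F(Y,\mu_I)-F(X,\mu_N))}\prod_{z\in I}\pi_z(X,dw_z)=\frac{Z(\mu_I,\zeta)}{Z(\mu_N,\zeta)}\ \mathbb E_I\int\Phi(Y,w)\prod_{z\in I}\pi'_z(Y,dw_z).\tag{4.3}$$

Let $D_z(X,w)=F(X+\sigma\delta_w,\mu_{\{z\}})-F(X,\mu_N)$. We claim that, for all choices of $w_z\in B_z$,
$$F(Y,\mu_I)-F(X,\mu_N)=\sum_{z\in I}D_z(X,w_z)+O(|I|b^{-2}).\tag{4.4}$$

Indeed, the error is $\frac12\sum_{z\ne z'}\langle\lambda_z,\lambda_{z'}\rangle$, where $\lambda_z=\delta_{w_z}-\chi_b(\cdot-z)$. By Newton's theorem, we may replace $\lambda_z$ by
$$\chi_{b^2/4}(\cdot-w_z)-\chi_{b^2/4}(\cdot-z).$$
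This density is the divergence of a field $E_z$ with $\|E_z\|_{L^2}\le C/b$, supported in $B(z,b^2/2)$. These discs are disjoint, and $0\le\langle\operatorname{div}E,\operatorname{div}E\rangle\le2\pi\|E\|_{L^2}^2$. Applying this inequality to $\sum_z E_z$ and to each $E_z$ proves (4.4).

Let $e_z=\int\mu_{\{z\}}\log\mu_{\{z\}}-\int\mu_N\log\mu_N$. These entropy increments are bounded, and they are additive over distinct sites. For a cutoff $M$, define
$$U_z(X)=e^{\alpha e_z}\int e^{-\beta D_z(X,w)}\,\mathbf 1\{D_z(X,w)\ge-M,\ X(B_z)\le M\}\ \pi_z(X,dw).$$
Then $0\le U_z\le M'$, for a constant $M'=M'(b,M)$. By (4.3), (4.4) and Lemma 4.1,
$$\mathbb E\prod_{z\in I}U_z\le\exp\big(\Psi_{N+\sigma|I|}-\Psi_N+C|I|b^{-\kappa}\big).\tag{4.5}$$

We next show that, for a suitable $M=M(b)$ independent of $N$ and $z$,
$$\mathbb EU_z\ge\exp\big(\Psi_{N+\sigma}-\Psi_N-Cb^{-\kappa}\big).\tag{4.6}$$
By (4.3) and Lemma 4.1, it suffices to show that the indicator in $U_z$ has integral at least $1-C/b$ under $\mathbb P_{\{z\}}(dY)\,\pi'_z(Y,dw)$.

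Lemma 2.3(1) gives $\mathbb P_{\{z\}}(Y(B_z)=0)\le C/b$, so this measure has mass at least $1-C/b$. Also $\mathbb E_{\{z\}}Y(B_z)\le Cb^2$.

Let $u=g*(Y-\mu_{\{z\}})$. Put $u^w=u-g(\cdot-w)$ if $\sigma=+1$, and $u^w=u$ if $\sigma=-1$. Then
$$D_z=\sigma\big(u^w(w)-u*\chi_b(z)\big)+O_b(1).$$
If $\sigma=+1$, then $u^w(w)\ge\bar u(w)-C$, because $\Delta u^w\le C$. If $\sigma=-1$, then $w$ is uniform in $B_z$. In both cases the negative part of $D_z$ satisfies
$$\int(D_z)_-\,d\pi'_z\le C_b\big(1+\operatorname{osc}_{B(z,2b)}\big).$$
Now (2.1) and Markov's inequality prove (4.6) for large $M$.

### 4.3 Conclusion

Let $k=\lfloor\varepsilon N\rfloor$, with $\varepsilon$ small depending on $b$. Since $0\le U_z\le M'$,
$$\sum_{z_1,\dots,z_k\ \text{distinct}}U_{z_1}\cdots U_{z_k}\ \ge\ \Big(\sum_{z\in\mathcal Z}U_z-kM'\Big)_+^k .$$
Divide by $|\mathcal Z|^k$ and take expectations. Jensen's inequality, (4.5) and (4.6) give
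$$\exp\big(\Psi_{N+\sigma}-\Psi_N-Cb^{-\kappa}\big)\le\frac{kM'}{|\mathcal Z|}+\exp\Big(\frac{\Psi_{N+\sigma k}-\Psi_N}k+Cb^{-\kappa}\Big).$$
Here $|\mathcal Z|\ge cNb^{-4}$. Let $N\to\infty$ using (1.1), then $\varepsilon\to0$, and then $b\to\infty$. We obtain
$$\limsup_{N\to\infty}\,(\Psi_{N+\sigma}-\Psi_N)\le-\sigma f_\beta .$$
The two signs together prove Theorem D. ∎

## 5. Proof of Theorem C

Constants may now depend on $k$ and $L_0$. Put
$$t_j=d(w_j),\qquad\ell(x)=\min_j\,(t_j+|x-w_j|),\qquad\varepsilon=k/N,\qquad\mu'=(1-\varepsilon)\mu_N,$$
$$\omega=\sum_j\omega_{w_j},\qquad\lambda=\sum_j\delta_{w_j}-\varepsilon\mu_N,\qquad\lambda_0=\omega-\varepsilon\mu_N .$$
The function $\ell$ is $1$-Lipschitz and at least $t$. The set $\{\ell\le b\}$ lies in $k$ discs of radius $b$.

### 5.1 Potential theory

Since $S$ is connected, each component of $\hat{\mathbb C}\setminus S$ is a smooth Jordan domain. By the Kellogg–Warschawski theorem, its Riemann map onto the unit disc is a smooth diffeomorphism of the closures. If $\varphi$ is the corresponding map for $\Sigma$, then
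$$G(x,w)=\log\Big|\frac{1-\varphi(x)\overline{\varphi(w)}}{\varphi(x)-\varphi(w)}\Big|,\qquad\operatorname{cr}(w)=\frac{1-|\varphi(w)|^2}{|\varphi'(w)|}.$$
For $|x|,|w|\le CR$, the numerator in $G$ is at least the denominator in modulus, and the denominator is at least $c|x-w|/R$. Hence, up to the boundary,
$$|D_x^iG(x,w)|\le C_i|x-w|^{-i}\quad(i\ge1),\qquad0\le G(x,w)\le\tfrac12\log\Big(1+\frac{Cd(x)d(w)}{|x-w|^2}\Big).\tag{5.1}$$
We also have $\operatorname{cr}(w)=2d(w)(1+O(d(w)/R))$.

The measure $\omega_w$ has density $\partial_{\mathbf n}G(\cdot,w)/2\pi$ with respect to arclength, and $g*(\delta_w-\omega_w)=G(\cdot,w)+\text{const}$. Since $\lambda_0$ has mass zero and is supported in $\Sigma$, it follows that
$$\langle\lambda,\lambda\rangle=\langle\lambda_0,\lambda_0\rangle+\sum_j\log\operatorname{cr}(w_j)+2\sum_{i<j}G(w_i,w_j).\tag{5.2}$$

**Lemma 5.1.** *For any fixed small $c_1>0$, there is a smooth field $J$, supported in $\{d\le c_1R\}$, such that*
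$$\operatorname{div}J=\varepsilon\mu_N\ \text{ in }\Sigma,\qquad J\cdot\mathbf n=\omega\ \text{ on }\partial\Sigma,\qquad|D^iJ|\le C\ell^{-1-i}\quad(i\le3).$$

**Proof.** By linearity and scaling, it suffices to treat one point $w$, in units where $R=1$. Let $\mathcal L$ be the boundary curve that carries $\omega_w$, parametrized by arclength $s$. Let $p(s)$ be the primitive of $\omega_w-1/|\mathcal L|$ with $p(0)=0$. It is periodic and bounded, and (5.1) gives $|p^{(i)}|\le C\ell^{-i}$.

In tubular coordinates $(s,y)$ around $\mathcal L$, set
$$\tilde p(s,y)=\int p(s+yv)\,\eta(v)\,dv,$$
where $\eta$ is a smooth probability density supported in $[-1,1]$. Then $|D^i\tilde p|\le C\ell^{-i}$. To see this, put the derivatives on $p$ where $|y|\le\ell/4$, and on $\eta$ elsewhere.

Cut off $\tilde p$ inside a fixed small tubular neighbourhood, and take its perpendicular gradient. With the appropriate sign, this divergence-free field has normal component $\omega_w-1/|\mathcal L|$ on $\mathcal L$.

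Finally, add a fixed smooth field with divergence $m$ in $S$, normal component $1/|\mathcal L|$ on $\mathcal L$, and normal component zero on the rest of $\partial S$. The Neumann problem provides such a field. ∎

Put $\psi=J/((1-\varepsilon)m(\cdot/R))$. On its support $\ell\le CR$, so $|D^i\psi|\le C\ell^{-1-i}$. The divergence theorem gives
$$\int\psi\cdot\nabla f\,d\mu'=\int f\,d\lambda_0\qquad(f\in W^{1,1}(\Sigma)).\tag{5.3}$$

### 5.2 The tilted gases

From now on $X$ has $N-k$ points, $\nu=X-\mu'$, and $\mathbb E_0$ refers to the gas $(\mu',\zeta)$. Expanding $F(X+\sum_j\delta_{w_j},\mu_N)$ gives the exact formula
$$\rho_k(w_1,\dots,w_k)=\frac{Z(\mu',\zeta)}{Z(\mu_N,\zeta)}\ e^{-\beta\sum_j\zeta(w_j)-\frac\beta2\langle\lambda,\lambda\rangle}\ \mathbb E_0\,e^{-\beta\nu(g*\lambda)}.\tag{5.4}$$

We smear the exterior charges. Put
$$\delta_j^*=\chi_{t_j/4}(\cdot-w_j),\qquad h=g*\Big(\sum_j\delta_j^*-\varepsilon\mu_N\Big).$$
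For $0\le s\le1$, let $\mathbb E_s$ refer to the gas $(\mu',\zeta+sh)$.

These gases are controlled, uniformly in all parameters. To see this, choose bumps $\sigma_j=\chi_{ct_j}(\cdot-w_j')$ supported in $\Sigma$, with $|w_j'-w_j|\le2t_j$. Then $g*(\delta_j^*-\sigma_j)=O(1)$ and $\sigma_j=O(t^{-2})$. For large $t$, Remark 2.2 therefore applies with $\eta=s(\sum_j\sigma_j-\varepsilon\mu_N)$.

The function $g*\lambda-h$ is nonnegative and supported in $\bigcup_jB(w_j,t_j/4)$. By (2.1), this set contains a particle with $\mathbb P_1$-probability $O(t^{-28})$. Hence
$$\log\mathbb E_0e^{-\beta\nu(g*\lambda)}=\log\mathbb E_0e^{-\beta\nu(h)}+O(t^{-28})=-\beta\int_0^1\mathbb E_s\nu(h)\,ds+O(t^{-28}).\tag{5.5}$$

### 5.3 The mean of $\nu(h)$

Define
$$G^*=\sum_j\int G(\cdot,y)\,\delta_j^*(y)\,dy,\qquad h^\sharp=\sum_jg*\delta_j^*+\varepsilon V_N .$$
Up to additive constants,
$$h=g*\lambda_0+G^*=h^\sharp-\varepsilon\zeta .$$
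On $\{d\le c_1R\}$ we have $|D^ih^\sharp|\le C\ell^{-i}$ for $1\le i\le3$.

The function $G^*$ vanishes on $\Sigma$, and it equals $\sum_jG(\cdot,w_j)$ outside the supports of the $\delta_j^*$. By (5.1) and the maximum principle, $0\le G^*\le C$.

By (5.3), $\nu(h)=\int\psi\cdot\nabla u\,d\mu'+X(G^*)$. The definition of $\mathcal R$ for the gas $(\mu',\zeta+sh)$ now gives the exact identity
$$\beta\,\mathbb E_s\nu(h)=\alpha\int\operatorname{div}\psi\,d\mu'+\mathcal R(\psi)-s\beta\,\mathbb E_sX(\psi\cdot\nabla h^\sharp)+\beta\,\mathbb E_sX(\varrho),\tag{5.6}$$
where $\varrho=G^*-(1-s\varepsilon)\,\psi\cdot\nabla\zeta$. We estimate the last three terms in turn.

*The Ward remainder.* Take a Whitney partition of unity on the support of $\psi$, subordinate to discs $B(y,\ell(y)/10)$. There are $O(1)$ discs at each dyadic scale $b\ge t/20$. A piece of $\psi$ at scale $b$ is $Cb^{-2}$ times a field as in Proposition 3.1. The gradient hypothesis of that proposition holds, since $|\nabla\mu'|+|\nabla h|\le C/\ell$ in $\Sigma$. Therefore
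$$|\mathcal R(\psi)|\le C\sum_bb^{-\kappa}\le Ct^{-\kappa}.$$

*The variance term.* Use the same partition and Lemma 2.3(1). Then apply (5.3), recalling that $h^\sharp=g*\lambda_0+\text{const}$ on $\Sigma$:
$$\mathbb E_sX(\psi\cdot\nabla h^\sharp)=\int\psi\cdot\nabla h^\sharp\,d\mu'+O(t^{-2}\log t)=\langle\lambda_0,\lambda_0\rangle+O(t^{-2}\log t).$$

*The exterior term.* We claim that $|\varrho|\le Cd^2/\ell^2$. On $\Sigma$ we have $\varrho=0$. Where $d\ge c\ell$, the claim follows from $G^*\le C$ and $|\psi\cdot\nabla\zeta|\le Cd/\ell$.

Suppose that $0<d(x)<c\ell(x)$, with $c$ small. The segment $[\hat x,x]$ then avoids the supports of the $\delta_j^*$, and it stays at distance at least $\ell(x)/4$ from every $w_j$. By (5.1), (1.3) and Lemma 5.1,
$$G^*(x)=2\pi\omega(\hat x)\,d+O(d^2/\ell^2),\qquad\psi\cdot\nabla\zeta(x)=\frac{2\pi\omega(\hat x)\,d}{1-\varepsilon}+O(d^2/\ell^2).$$
The leading terms cancel up to $O(\varepsilon d/\ell)=O(d/\ell^2)$. So the claim holds up to this additional error, and in all cases
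$$|\varrho|\le C(d+d^2)/\ell^2 .$$
By (2.1) and (1.5), summing over dyadic scales, we obtain $\mathbb E_sX(|\varrho|)\le C\sum_bb^{-1}\le C/t$.

### 5.4 Conclusion

Insert these three estimates in (5.6) and (5.5):
$$\log\mathbb E_0e^{-\beta\nu(g*\lambda)}=\frac\beta2\langle\lambda_0,\lambda_0\rangle-\alpha\int\operatorname{div}\psi\,d\mu'+O(t^{-\kappa}).$$
In $\Sigma$ we have $\mu'\operatorname{div}\psi=\operatorname{div}J-J\cdot\nabla\log\mu_N$. By (5.3),
$$\int\operatorname{div}\psi\,d\mu'=k+\varepsilon\int\mu_N\log\mu_N-\sum_j\log\tilde m(w_j).$$
Finally, (4.1) and the definition of $\Psi$ give
$$\log\frac{Z(\mu',\zeta)}{Z(\mu_N,\zeta)}=\Psi_{N-k}-\Psi_N+\alpha\Big(k+\varepsilon\int\mu_N\log\mu_N\Big)+O(1/R).$$
Substituting these three formulas and (5.2) in (5.4) proves Theorem C. ∎

## 6. Proofs of Theorems A and B and Corollary E

**Proof of Theorem B.** By Proposition 2.1, (1.4) and (1.5), the expected number of particles with $\beta\zeta>2\log N$ is at most
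$$CN^{-1}\int_{\Sigma^c}e^{-\beta\zeta/2}\le CN^{-1/2}.$$
We may therefore discard those particles.

Fix $y_0\in\mathbb R$. On the region $a_N+y_0\le\beta\zeta\le2\log N$, the distance $d$ is comparable to $\sqrt{\log N}$. Use the coordinates $p=\hat x/R$ and $y=\beta\zeta(x)-a_N$ there. By (1.3), uniformly on this region,
$$\pi\beta m(p)\,d^2=a_N+y+o(1),\qquad dx=(1+o(1))\,\frac{R\,|dp|\,dy}{2\pi\beta m(p)\,d}.$$
By Theorems C and D, in the form (1.2), the one-point intensity with respect to $|dp|\,dy$ is
$$(1+o(1))\,\frac{e^{f_\beta}m(p)^{-\beta/4}}{\pi\beta}\Big(\frac{\pi\beta m(p)}{4(a_N+y)}\Big)^{(\beta+2)/4}Re^{-a_N-y}.$$
Since $Re^{-a_N}=(\log N)^{(\beta+2)/4}$, this is at most $Ce^{-y}$, and it converges pointwise to $C_\beta\sqrt{m(p)}\,e^{-y}$.

By Theorems C and D again, the $k$-point intensity is the product of the one-point intensities, multiplied by $(1+o(1))\prod_{i<j}e^{-\beta G(w_i,w_j)}$. The last product is at most $1$. By (5.1), it tends to $1$ whenever the boundary coordinates $p_j$ are distinct.

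By dominated convergence, all joint factorial moments of the counts in disjoint Borel subsets of $\partial S\times[y_0,\infty)$ converge to those of the Poisson process. The method of moments completes the proof. ∎

**Proof of Theorem A.** More generally, let $V$ be radial and satisfy (H). Let $r_0$ be the outer radius of $S$, and let $m_0$ be the value of $m$ there. Put
$$b_N=a_N+\log(2\pi r_0\sqrt{m_0}\,C_\beta).$$
Apply Theorem B on the outer circle and use (1.3). The variable $\pi\beta m_0(\max_i|x_i|-r_0R)_+^2-b_N$ converges in law to a standard Gumbel variable. Taking square roots, so does
$$2\sqrt{\pi\beta m_0b_N}\,\big(\max_i|x_i|-r_0\sqrt N\big)-2b_N .$$
For β-Ginibre we have $r_0=1$, $m_0=1/\pi$ and $2b_N=\gamma_N$. ∎

**Proof of Corollary E.** The squared modulus of the Laughlin state is the β-Ginibre density with $\beta=2q$. Its one-point function is
$$\rho_1(x)=\frac q\pi\sum_{j=0}^{j_*}n_j\,\frac{(q|x|^2)^j}{j!}\,e^{-q|x|^2}.$$
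Outside $\Sigma$ we have
$$2\zeta(x)=|x|^2-N-N\log(|x|^2/N),\qquad\operatorname{cr}(x)=(|x|^2-N)/\sqrt N.$$

Fix $y>0$ and take $|x|^2=Ne^{y/L}$, so that $d(x)\to\infty$. Put $P_j=e^{-qN}(qN)^j/j!$. Theorems C and D give
$$\frac q\pi\sum_{i=0}^{j_*}n_{j_*-i}\,P_{j_*-i}\,e^{-iy/L}\sim e^{f_{2q}}\,\pi^{q/2-1}\Big(\frac L{\sqrt N}\Big)^qy^{-q}.$$
The function $y^{-q}$ is the Laplace transform of $v^{q-1}dv/(q-1)!$. The continuity theorem for Laplace transforms of positive measures [F, XIII.1] therefore gives
$$\frac q\pi\sum_{0\le i\le L}n_{j_*-i}\,P_{j_*-i}\sim\frac{e^{f_{2q}}\,\pi^{q/2-1}}{q!}\Big(\frac L{\sqrt N}\Big)^q .$$
By Stirling's formula, $P_{j_*-i}\sim(2\pi qN)^{-1/2}$ uniformly for $i\le L$. The corollary follows. ∎
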